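\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\setlist[enumerate]{label=\normalfont(\alph*)}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathbb D}
\newcommand{\B}{\mathbb B}
\newcommand{\cB}{\overline{\mathbb B}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\artanh}{artanh}

\title{The corona theorem fails on the unit ball}
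\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H^\infty(\B_d)$ be the algebra of bounded holomorphic functions on the unit ball of $\C^d$, where $d\ge2$. We show that the ball is not dense in the maximal ideal space of this algebra, so the corona problem for the ball has a negative answer. More generally, $H^\infty(\Omega)$ is a retract of $H^\infty(\B_d)$ for every simply connected domain $\Omega$ of any dimension. The ball may be replaced by any bounded domain in $\C^d$ with $C^2$ boundary, or by its intersection with a homogeneous variety of dimension at least two. It also follows that the Banach spaces $H^\infty(\B_d)$, $d\ge2$, are mutually isomorphic and fail the approximation property. The main step is to arrange finitely many copies of a connected union of discs so that every bounded function is almost constant on one of them.
\end{abstract}

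\maketitle

\section{Introduction}

Let $\B_d$ be the open unit ball of $\C^d$. For a proper radical homogeneous ideal $I\subset\C[z_1,\ldots,z_d]$ with vanishing locus $V(I)$, put $Z^0(I)=V(I)\cap\B_d$. The universal operator algebra for commuting row contractions satisfying the relations in $I$ is an algebra of holomorphic functions on $Z^0(I)$, and so is its weak closure. Davidson, Ramsey and Shalit \cite{DRS1} and Hartz \cite{Hartz} classified these algebras up to topological isomorphism. The classification rests on recovering the variety from the maximal ideal space. In the weakly closed case this space is very large, and its structure is a main difficulty for more general varieties \cite{DRS2}.

The first question about the maximal ideal space of an algebra of bounded holomorphic functions on a set $Z$ is whether $Z$ is dense in it. Equivalently, if $f_1,\ldots,f_n$ belong to the algebra and $\sum|f_i|^2$ is bounded below on $Z$, can one solve $\sum f_ig_i=1$ in the algebra? If so, one says that the \emph{corona theorem} holds. Costea, Sawyer and Wick \cite{CSW} proved it for the multiplier algebra of the Drury--Arveson space, which is the weakly closed algebra above for $I=0$. We are concerned with the algebra $H^\infty(Z)$ of all bounded holomorphic functions.

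Carleson \cite{Carleson} proved the corona theorem for the unit disc $\D$ in 1962, and the case of $\B_d$ with $d\ge2$ has been a central problem since then; see \cite{history}. On the ball, solutions are known to exist in larger spaces, such as BMO and the Hardy spaces \cite{Varopoulos,Amar}. Counterexamples were given by Cole for a Riemann surface \cite[Chapter 4]{Gamelin}, and by Sibony \cite{Sibony87} and Forn\ae ss and Sibony \cite{FS} for specially constructed smooth, weakly pseudoconvex domains. To the best of our knowledge, none was known for any strongly pseudoconvex domain. A positive answer for the ball was announced in \cite{KR}; the following theorem contradicts that announcement.

\begin{thm}\label{thm:corona}
Let $d\ge2$. Let $Z$ be the ball $\B_d$, or any bounded domain in $\C^d$ with $C^2$ boundary, or $Z^0(I)$ with $\dim V(I)\ge2$. For every $0<\delta<1$, there are $f_1,f_2\in H^\infty(Z)$ with
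\[
 \delta<|f_1|^2+|f_2|^2<1\quad\text{on }Z
\]
such that $f_1g_1+f_2g_2=1$ has no solution $g_1,g_2\in H^\infty(Z)$.
\end{thm}

We deduce this from a structure theorem, in which the dimension $N$ is unrelated to that of $Z$.

\begin{thm}\label{thm:retract}
Let $Z$ be as in Theorem \ref{thm:corona}, and let $\Omega\subset\C^N$ be a simply connected domain. Then there are a holomorphic map $f:Z\to\Omega$ and a unital contractive homomorphism $\Theta:H^\infty(Z)\to H^\infty(\Omega)$ such that
\[
 \Theta(G\circ f)=G\quad\text{for all }G\in H^\infty(\Omega).
\]
\end{thm}

Theorem \ref{thm:corona} is obtained by taking for $\Omega$ a spherical shell in $\C^2$. Other choices of $\Omega$ give the following.

\begin{thm}\label{thm:banach}
The Banach spaces $H^\infty(\B_d)$, $d\ge2$, are mutually isomorphic. Each contains a complemented copy of $\mathcal B(\ell^2)$, and hence fails the approximation property.
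\end{thm}

The paper is organized as follows. Section 2 reduces Theorem \ref{thm:retract} to Theorem \ref{thm:finite}, a statement about finitely many points of $\B_2$. Section 3 provides a way of deforming holomorphic maps near arcs in the sphere. In Section 4, we use it to join the discs on which a map takes a given value into one connected set. Section 5 contains the main construction, which forces every bounded function to be almost constant on some copy of that set. The consequences are drawn in Section 6. The polydisc and planar domains are not covered by our argument.

Several ingredients are classical. Making bounded functions factor through a map is the idea behind Cole's example. Dominating sequences are due to Brown, Shields and Zeller \cite{BSZ}, and Sibony \cite{Sibony75} used them to force bounded functions to extend. Analytic structure in a maximal ideal space was obtained from limits of discs by Hoffman \cite{Hoffman}. We also use Poincar\'e series and the standard device of composing a peak function with a conformal map onto a thin domain.

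\section{Retractions and finite sets of points}

From now on, $\B=\B_2$ and $\Omega$ is a simply connected domain in $\C^N$. We write $|\cdot|$ for the Euclidean norm and $A(\B)$ for the ball algebra. Let $A(\B,\Omega)$ be the set of continuous maps $\cB\to\Omega$ that are holomorphic in $\B$, and let $\cH_m$ be the set of holomorphic maps $\B\to\overline{\B_m}$. The letter $C$ denotes constants that may change from line to line.

A \emph{disc} is a non-empty intersection $D$ of $\B$ with an affine complex line, and $\partial D=\overline D\cap\partial\B$. A finite family of discs is \emph{separated} if their closures are pairwise disjoint. Automorphisms of $\B$ are holomorphic near $\cB$ and permute the discs transitively \cite[Chapter 2]{Rudin}. The disc $\Delta=\B\cap\{z_2=0\}$ is preserved by the automorphisms
\[
 \tau_a(z)=\Big(\frac{z_1+a}{1+\bar az_1},\frac{\sqrt{1-|a|^2}\,z_2}{1+\bar az_1}\Big),\qquad a\in\D,
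\]
and $\tau_a^{-1}=\tau_{-a}$.

Sections 3 to 5 are devoted to the proof of the following result.

\begin{thm}\label{thm:finite}
Let $f\in A(\B,\Omega)$, and let $\cD$ be a separated family of discs on each of which $f$ is constant. Let $P\subset\B$ be finite, $m\ge1$ and $\eps>0$. Then there are $F\in A(\B,\Omega)$ and a finite set $\cG\subset\Aut(\B)$ with these properties.
\begin{enumerate}
\item $|F\circ\gamma-f|<\eps$ on $P$ for every $\gamma\in\cG$.
\item For every $g\in\cH_m$, there is $\gamma\in\cG$ such that $|g(\gamma p)-g(\gamma p')|\le\eps$ for all $p,p'\in P\cap\bigcup\cD$ with $f(p)=f(p')$.
\end{enumerate}
Moreover, $F(0)\in\Omega$ can be prescribed.
\end{thm}

Thus $F$ contains several approximate copies of $f|_P$, and each bounded function almost factors through $f$ on one of them. In this section, we explain how Theorem \ref{thm:retract} follows. Only one feature of $Z$ is needed.

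\begin{defn}
A reduced complex space $Z$ is \emph{ball-like} if there are holomorphic maps $\pi_k:Z\to\B$ and $\sigma_k:\B\to Z$, numbers $0<r_k<1$, and a holomorphic function $u$ on $Z$ with $\re u>0$, such that
\[
 \pi_k(\sigma_k(z))=r_kz,\qquad r_k\to1,\qquad u(\sigma_k(0))\to0.
\]
\end{defn}

\begin{lem}\label{lem:examples}
Each $Z$ in Theorem \ref{thm:corona} is ball-like.
\end{lem}

\begin{proof}
Let $Z=Z^0(I)$; this includes the ball. Choose a regular point $\zeta$ of $V(I)$ with $|\zeta|=1$ at which the dimension is at least two. The tangent space contains $\zeta$ and a unit vector $\eta\perp\zeta$. Take a holomorphic curve $c$ in $V(I)$ with $c(0)=\zeta$ and $c'(0)=\eta$. After dividing by $\langle c,\zeta\rangle$ and reparametrizing, we have $c(t)=\zeta+t\eta+h(t)$, where $h(t)=O(t^2)$ is orthogonal to $\zeta$ and $\eta$. Put
\[
 \pi(x)=(\langle x,\zeta\rangle,\langle x,\eta\rangle),\qquad \sigma(z)=z_1c(z_2/z_1).
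\]
For $z$ near $(1,0)$, we have $\sigma(z)\in V(I)$, $\pi(\sigma(z))=z$ and $|\sigma(z)|^2\le|z|^2+C|z_2|^4$. Fix $r<1$. As $s\uparrow1$, the sets $\tau_s(r\B)$ shrink to $(1,0)$, and on them
\[
 1-|z|^2\ge\tfrac14(1-s^2)(1-r^2),\qquad |z_2|^2\le(1-s^2)(1-r)^{-2}.
\]
So $\sigma$ maps $\tau_s(r\B)$ into $Z$ if $s$ is close to $1$. Given $r_k\to1$, choose such $s_k\to1$, and take $\pi_k=\tau_{s_k}^{-1}\circ\pi$, $\sigma_k(z)=\sigma(\tau_{s_k}(r_kz))$ and $u(x)=1-\langle x,\zeta\rangle$.

Now let $Z\subset\C^d$ be a bounded domain with $C^2$ boundary, and let $p\in\overline Z$ have maximal norm. Then $Z$ lies in a ball whose boundary passes through $p$. At such a point, the squeezing function of $Z$ tends to $1$, by a theorem of Kim and Zhang \cite{KZ}. That is, if $a_k\to p$ in $Z$, there are $r_k\to1$ and injective holomorphic maps $\iota_k:Z\to\B_d$ with $\iota_k(a_k)=0$ and $r_k\B_d\subset\iota_k(Z)$. Let $\pi_k$ consist of the first two coordinates of $\iota_k$, and put $\sigma_k(z)=\iota_k^{-1}(r_kz,0)$ and $u(x)=|p|^2-\langle x,p\rangle$.
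\end{proof}

On a ball-like space, a sequence of maps can be combined into a single one.

\begin{lem}\label{lem:assemble}
Let $Z$ be ball-like and $w_0\in\Omega$. For $n\ge1$, let $F_n\in A(\B,\Omega)$ satisfy $F_n(0)=w_0$, and let $P_n\subset\B$ be finite. Then there are holomorphic maps $f:Z\to\Omega$ and $\lambda_n:\B\to Z$ such that $|f\circ\lambda_n-F_n|<1/n$ on $P_n$ for all $n$.
\end{lem}

\begin{proof}
By the Schwarz--Pick lemma, $u\circ\sigma_k\to0$ pointwise on $\B$. Starting with $f_0=w_0$, we construct holomorphic maps $f_n$ with relatively compact range in $\Omega$ such that $f_n(x)\to w_0$ as $u(x)\to0$.

Given $f_{n-1}$, choose $0<\eps_n<1/(4n)$ which is less than one third of the distance from $f_{n-1}(Z)\cup F_n(\cB)$ to $\C^N\setminus\Omega$, and at most $\eps_{n-1}/2$ if $n>1$. Choose $0<c<1/n$ such that $|f_{n-1}-w_0|<\eps_n$ where $|u|<c$, and such that $|u|>c$ on $\lambda_j(P_j)$ for $j<n$. For $a,b>0$ and an index $k$, put
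\[
 \theta=\frac{u}{u+a}\cdot\frac{b}{u+b},\qquad f_n=f_{n-1}+F_n(\theta\pi_k)-w_0,\qquad\lambda_n=\sigma_k.
\]
Note that $|\theta|\le\min(1,|u|/a,b/|u|)$. In particular, $f_n\to w_0$ as $u\to0$. Fix $b$ so small that $|f_n-f_{n-1}|<\eps_n$ where $|u|\ge c$, whatever $a$ and $k$ are. Where $|u|<c$, the map $f_n$ is within $\eps_n$ of $F_n(\theta\pi_k)$. So the range of $f_n$ is relatively compact in $\Omega$. Taking first $k$ large and then $a$ small, we make $|u\circ\sigma_k|<c$ and $\theta\circ\sigma_k$ close to $1$ on $P_n$, and obtain $|f_n\circ\lambda_n-F_n|<2\eps_n$ there.

The sequence $(f_n)$ converges locally uniformly to a holomorphic map $f$. For $x\in Z$ and large $n$, we have $|f(x)-f_{n-1}(x)|\le2\eps_n$, so $f(x)\in\Omega$. Finally, $|f\circ\lambda_n-F_n|\le3\eps_n$ on $P_n$.
\end{proof}

The next lemma supplies the maps to which Theorem \ref{thm:finite} will be applied.

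\begin{lem}\label{lem:runge}
Let $\varphi_1,\ldots,\varphi_n:\overline\D\to\Omega$ be affine complex maps, and let $T\subset\D$ be finite. Then there are holomorphic maps $\varphi$ from a neighborhood of $\overline\D$ to $\Omega$ and $\psi_l:\D\to\D$ such that $\varphi\circ\psi_l=\varphi_l$ on $T$ for all $l$.
\end{lem}

\begin{proof}
Let $K$ be the union of the segment $[3,3n]$ and the discs $3l+\overline\D$, $1\le l\le n$. The maps $3l+t\mapsto\varphi_l(t)$ extend to a continuous map $K\to\Omega$. By Mergelyan's theorem and Lagrange interpolation, there is a polynomial map $p$ with $p(K)\subset\Omega$ and $p(3l+t)=\varphi_l(t)$ for $t\in T$. The set $K$ has a simply connected neighborhood $U$ with $p(U)\subset\Omega$. A dilation of the Riemann map of $U$ is a conformal map $\kappa$ from a neighborhood of $\overline\D$ into $U$ with $K\subset\kappa(\D)$. Take $\varphi=p\circ\kappa$ and $\psi_l(t)=\kappa^{-1}(3l+t)$.
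\end{proof}

\begin{prop}\label{prop:reduction}
Theorem \ref{thm:finite} implies the conclusion of Theorem \ref{thm:retract} for every ball-like space $Z$.
\end{prop}

\begin{proof}
Let $\Omega_\Q$ and $T$ be the sets of points of $\Omega$ and of $\D$ with coordinates in $\Q+i\Q$. Let $(T_n)$ be an increasing sequence of finite sets with union $T$. Let $\varphi_1,\varphi_2,\ldots$ enumerate those maps $t\mapsto w+rte_\nu$ which send $\overline\D$ into $\Omega$, where $w\in\Omega_\Q$, $r>0$ is rational and $e_\nu$ is a standard basis vector. Fix $w_0\in\Omega$.

For each $n$, apply Lemma \ref{lem:runge} to $\varphi_1,\ldots,\varphi_n$ and $T_n$, and call the resulting maps $\varphi^n$ and $\psi^n_l$. Then apply Theorem \ref{thm:finite}, with $m=n$ and $\eps=1/n$, to the map $z\mapsto\varphi^n(z_1)$, the points $(\psi_l^n(t),0)$ and the discs $\{z_1=\psi^n_l(t)\}$, where $l\le n$ and $t\in T_n$. We obtain $F_n$ and $\cG_n$, with $F_n(0)=w_0$. Let $P_n$ consist of the images of these points under $\cG_n$, and let $f$ and $\lambda_n$ be given by Lemma \ref{lem:assemble}.

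For an index $i=(n,\gamma)$ with $\gamma\in\cG_n$, and for $l\le n$, define $\xi_{i,l}:\D\to Z$ by $\xi_{i,l}(t)=\lambda_n(\gamma(\psi^n_l(t),0))$. Then
\begin{equation}\label{eq:values}
 |f(\xi_{i,l}(t))-\varphi_l(t)|<2/n\qquad(t\in T_n).
\end{equation}
Given a finite set $E\subset H^\infty(Z)$, $\eps>0$ and $n_0$, consider the set of indices $i=(n,\gamma)$ with $n\ge n_0$ such that
\[
 |g(\xi_{i,l}(t))-g(\xi_{i,l'}(t'))|\le\eps\qquad(g\in E)
\]
whenever $l,l'\le n$, $t,t'\in T_n$ and $\varphi_l(t)=\varphi_{l'}(t')$. This set is non-empty: for large $n$, apply Theorem \ref{thm:finite}\,(b) to a fixed small multiple of $(g\circ\lambda_n)_{g\in E}$. These sets form a filter base, so they belong to an ultrafilter $\mathcal U$.

Let $g\in H^\infty(Z)$. By Montel's theorem, $g_l=\lim_{\mathcal U}g\circ\xi_{i,l}$ is holomorphic on $\D$ and bounded by $\|g\|_\infty$. By the choice of $\mathcal U$, the formula
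\[
 \Theta(g)(\varphi_l(t))=g_l(t)\qquad(l\ge1,\ t\in T)
\]
defines a function on $\Omega_\Q$. The Schwarz lemma, applied to the $g_l$ one coordinate at a time, shows that every point of $\Omega$ has a neighborhood in which this function is Lipschitz. So it extends continuously to $\Omega$, and $\Theta(g)\circ\varphi_l=g_l$ on $\D$. Every closed disc in $\Omega$ parallel to a coordinate axis is a limit of the $\varphi_l$. Hence $\Theta(g)$ is holomorphic in each variable, and therefore holomorphic.

The map $\Theta$ is a unital contractive homomorphism, since this is true of evaluation at each point of $\Omega_\Q$. By \eqref{eq:values}, $\Theta(G\circ f)=G$ on $\Omega_\Q$, and hence on $\Omega$.
\end{proof}

\section{Deformations along real arcs}

By a \emph{real arc} we mean a set $\{\zeta\cos t+\eta\sin t:0\le t\le t_0\}\subset\partial\B$, where $\zeta,\eta$ is an orthonormal basis of $\C^2$ and $0<t_0\le\pi/2$. A real arc meets each affine complex line in at most two points.

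\begin{lem}\label{lem:arcs}
\leavevmode
\begin{enumerate}
\item Any two distinct points of a connected open set $U\subset\partial\B$ are joined by a path in $U$ made up of finitely many real arcs.
\item If $\Gamma$ is a finite union of real arcs, then $A(\B)|_\Gamma=C(\Gamma)$, and there is $p\in A(\B)$ with $p=1$ on $\Gamma$ and $|p|<1$ on $\cB\setminus\Gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $\xi(z)=(-\bar z_2,\bar z_1)$. The integral curves of the vector fields $\xi$ and $i\xi$ are $z\cos t+\xi(z)\sin t$ and $z\cos t+i\xi(z)\sin t$, so they consist of real arcs. The Lie bracket of these fields is $\pm2iz$, and $\xi(z),i\xi(z),iz$ span the tangent space of the sphere. The Chow--Rashevskii theorem \cite[Chapter 5]{AS} now says that any two points of $U$ are joined by finitely many pieces of integral curves in $U$.

(b) The polynomial $1-\langle z,\zeta\rangle^2-\langle z,\eta\rangle^2$ vanishes on the corresponding arc and has no zeros in $\B$. So $\Gamma$ is a compact subset of the zero set of a function in $A(\B)$ without zeros in $\B$. For compact subsets of the sphere, being such a zero set, an interpolation set or a peak set are equivalent \cite[Theorem 10.1.2]{Rudin}. Compact subsets of interpolation sets are interpolation sets, and the assertion follows.
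\end{proof}

Consequently, homotopies on $\Gamma$ can be approximately realized by holomorphic maps into $\Omega$.

\begin{lem}\label{lem:deform}
Let $\Gamma$ be a finite union of real arcs, $f\in A(\B,\Omega)$ and $h\in A(\B)$. Let $H:\Gamma\times[0,1]\to\Omega$ be continuous, with $H(z,t)=f(z)$ whenever $th(z)=0$. Given a finite set $P\subset\B$ and $\eps>0$, there is $F\in A(\B,\Omega)$ such that $F=f$ on the zero set of $h$, $|F-f|<\eps$ on $P$, and $|F-H(\cdot,1)|<\eps$ on $\Gamma$.
\end{lem}

\begin{proof}
As $H-f$ vanishes on the zero set of $th$, it is a uniform limit on $\Gamma\times[0,1]$ of products $th(z)v(z,t)$ with $v$ continuous. By Weierstrass' theorem and Lemma \ref{lem:arcs}\,(b), we may take $v$ to be a polynomial in $t$ with coefficients in $A(\B)^N$. Choose $v$ so that
\[
 G(z,t)=f(z)+th(z)v(z,t),\qquad(z,t)\in\cB\times\C,
\]
maps $\Gamma\times[0,1]$ into $\Omega$ and is within $\eps$ of $H$ there.

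For $\kappa>0$, let $\Gamma_\kappa$ be the $\kappa$-neighborhood of $\Gamma$ in $\cB$, and let $Q_\kappa\subset\C$ be the rectangle $(-\kappa,1)\times(-\kappa,\kappa)$. By compactness, we can fix $\kappa$ such that $G$ maps both $\Gamma_\kappa\times\overline{Q_\kappa}$ and $\cB\times\{|t|\le\kappa\}$ into $\Omega$. Let $\theta:\D\to Q_\kappa$ be conformal, extended continuously to the boundary, with $\theta(0)=0$ and $\theta(1)=1$. Put $q=\theta\circ p^n$, where $p$ is the peak function of $\Gamma$. Then $q=1$ on $\Gamma$, and $q\to0$ uniformly on compact subsets of $\cB\setminus\Gamma$ as $n\to\infty$. For large $n$, the map $F(z)=G(z,q(z))$ has all the required properties.
\end{proof}

We also fix some notation for a disc $D$. Let $\ell_D$ be an affine function whose zero set is the line containing $D$. Conjugating $z\mapsto(z_1,0)$ by an automorphism gives a retraction $R_D:\cB\to\overline D$ which is holomorphic near $\cB$. If $h$ is a polynomial without zeros on $\overline D$, then $h/(h\circ R_D)$ is holomorphic near $\cB$, equals $1$ on $\overline D$, and vanishes wherever $h$ does.

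\section{Reduction to connected unions of discs}

Our aim in this section is to join all discs on which $f$ takes a given value $w$. It will be important that the new map equals $w$ exactly on the connecting discs.

\begin{defn}
A \emph{web} is a non-empty finite family of discs whose union is connected and whose boundary circles are pairwise disjoint.
\end{defn}

\begin{prop}\label{prop:connect}
Let $f\in A(\B,\Omega)$ and $w\in\Omega$. Let $\cD$ be a separated family, partitioned into possibly empty subfamilies $\cD_0$ and $\cD_1$, with $f=w$ on $\bigcup\cD_0$. Let $P\subset\B$ be finite and $\eps>0$. Then there are $F\in A(\B,\Omega)$ and a web $\cX\supset\cD_0$ such that
\begin{enumerate}
\item $\overline E\cap\overline D=\emptyset$ for all $E\in\cX$ and $D\in\cD_1$;
\item $F=f$ on $\bigcup\cD$, and $|F-f|<\eps$ on $P$;
\item $F=w$ on $\bigcup\cX$, and $|F-w|\le C|\ell_E|^4$ on $\cB$ for some $E\in\cX$.
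\end{enumerate}
\end{prop}

\begin{proof}
The complement $U$ of the circles $\partial D$, $D\in\cD_1$, in the three-dimensional sphere $\partial\B$ is connected. By Lemma \ref{lem:arcs}\,(a), there is a non-empty connected finite union $\Gamma\subset U$ of real arcs such that, for each $D\in\cD_0$, one of the arcs has an endpoint on $\partial D$.

\emph{Step 1: small discs along $\Gamma$.}
Let $\delta>0$ be small. Divide each arc into pieces of length between $\delta/2$ and $\delta$, and let $\zeta_j$ be the distinct endpoints of the pieces. For $r\in[\cos2\delta,\cos\delta]$, put
\[
 D_j=\{z\in\B:\langle z,\zeta_j\rangle=r\},\qquad\cX=\cD_0\cup\{D_j\}_j.
\]
Then $1-r$ is comparable to $\delta^2$, and $\overline{D_j}$ lies within distance $2\delta$ of $\zeta_j$. So (a) holds for small $\delta$.

If $\zeta_j$ and $\zeta_k$ are the endpoints of a piece of length $t$, then $\langle\zeta_j,\zeta_k\rangle=\cos t$. The point $r(\zeta_j+\zeta_k)/(1+\cos t)$ has norm $r/\cos(t/2)<1$ and belongs to $D_j\cap D_k$. If an endpoint $\zeta_j$ of one of the original arcs lies on $\partial D$ with $D\in\cD_0$, write the line of $D$ as $\zeta_j+\C v$ with $\langle v,\zeta_j\rangle=1$. The point $\zeta_j-(1-r)v$ has squared norm $1-2(1-r)+(1-r)^2|v|^2$, so it belongs to $D\cap D_j$ for small $\delta$. Hence $\bigcup\cX$ is connected.

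The intersection of the lines of $D_j$ and $D_k$, $j\ne k$, is empty or of the form $\{rz_0\}$ with $z_0$ independent of $r$. The line of $D_j$ meets that of $D\in\cD_0$ either for at most one $r$, or in a point which is an injective affine function of $r$. So after excluding finitely many values of $r$, the boundary circles are pairwise disjoint and $\cX$ is a web.

\emph{Step 2: a bounded function vanishing on the small discs.}
Let $h_1=\prod_{D\in\cD_1}\ell_D$, which has no zeros near $\Gamma$, and put
\[
 b_j(z)=\frac{1-r^2}{1-r\langle z,\zeta_j\rangle}\cdot\frac{h_1(z)}{h_1(R_{D_j}z)},\qquad B=\prod_j(1-b_j)^4.
\]
Then $B=1$ on $\bigcup\cD_1$. Since $1-b_j$ is holomorphic near $\cB$ and vanishes on $D_j$, we have $|B|\le C_\delta|\ell_{D_j}|^4$ on $\cB$ for each $j$. The inequality
\[
 |1-r\langle z,\zeta_j\rangle|\ge(1-r)+\tfrac r2|z-\zeta_j|^2\qquad(z\in\cB)
\]
gives $|b_j(z)|\le C\delta^2/(\delta^2+|z-\zeta_j|^2)$, with $C$ independent of $\delta$. For $t\ge\delta$, at most $Ct/\delta$ of the points $\zeta_j$ lie within distance $t$ of $z$. Summing over dyadic values of $t/\delta$, we find that $\sum_j|b_j|\le C$ on $\cB$. Moreover, $\sum_j|b_j|\le C\delta/t^2$ at distance at least $t$ from $\Gamma$. Therefore $|B|\le M$ for a constant $M$ independent of $\delta$, and $B\to1$ uniformly on compact subsets of $\cB\setminus\Gamma$ as $\delta\to0$.

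\emph{Step 3: the map $F$.}
Let $h=\prod_{D\in\cD}\ell_D$. The set $\Gamma$ is a finite graph. The function $h$ has finitely many zeros on it, which we include among the vertices, and $f=w$ at these zeros. There is a homotopy $H$ in $\Omega$ from $f|_\Gamma$ to the constant $w$ which is stationary at the zeros of $h$. Indeed, we may choose paths for the vertices and then extend over the edges, because $\Omega$ is simply connected.

Choose $0<\eps'<\eps$ such that the closed ball of radius $M\eps'$ about $w$ lies in $\Omega$. Lemma \ref{lem:deform} gives $\widetilde F\in A(\B,\Omega)$ with $\widetilde F=f$ on $\bigcup\cD$, $|\widetilde F-f|<\eps$ on $P$, and $|\widetilde F-w|<\eps'$ on $\Gamma$. Put
\[
 F=w+B\cdot(\widetilde F-w).
\]
On the neighborhood $\{|\widetilde F-w|<\eps'\}$ of $\Gamma$, this map takes values in $\Omega$. Outside this neighborhood, and on $P$, it tends uniformly to $\widetilde F$ as $\delta\to0$. So for small $\delta$, we have $F\in A(\B,\Omega)$, and (b) and (c) hold.
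\end{proof}

\section{A rigidity result}

Until the end of the proof of Theorem \ref{thm:rigid}, we fix a web $\cX$ containing $\Delta$, with union $X$. We also fix a continuous function $\rho:\cB\to[0,\infty)$ such that
\begin{equation}\label{eq:rho}
 \rho=0\text{ on }\overline X,\qquad\rho(z)\le C|z_2|^4.
\end{equation}
For $\gamma\in\Aut(\B)$, write $\rho_\gamma=\rho\circ\gamma^{-1}$. The \emph{discs of} a set $\cG\subset\Aut(\B)$ are the discs $\gamma E$ with $\gamma\in\cG$ and $E\in\cX$. The same disc may arise from many pairs $(\gamma,E)$.

\begin{defn}
A non-empty finite set $\cG\subset\Aut(\B)$ is \emph{$\eps$-sparse} if
\begin{enumerate}[label=\normalfont(S\arabic*)]
\item $\sum_{\gamma\in\cG}\rho_\gamma\le\max_{\gamma\in\cG}\rho_\gamma+\eps$ on $\cB$;
\item $\sum_{\gamma\in\cG}\rho_\gamma\le\eps$ on the closure of each disc of $\cG$;
\item distinct discs of $\cG$ have disjoint boundary circles.
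\end{enumerate}
\end{defn}

The set $\{\mathrm{id}\}$ is $0$-sparse. The key point is that a sparse set can be enlarged, at arbitrarily small cost, until the points $\gamma(0)$ control all bounded functions on any one of its discs.

\begin{lem}\label{lem:enlarge}
Let $\cG$ be $\eps$-sparse, let $K$ be a compact subset of a disc $D$ of $\cG$, and let $m\ge1$ and $\eta>0$. Then there is an $(\eps+\eta)$-sparse set $\cG'\supset\cG$ such that
\[
 \max_K|g|\le\max_{\gamma\in\cG'}|g(\gamma(0))|+\eta\quad\text{for all }g\in\cH_m.
\]
\end{lem}

\begin{proof}
Composing all elements of $\cG$ on the left with one automorphism, we may assume that $D=\Delta$. Let $\beta(\lambda,a)=\artanh|(\lambda-a)/(1-\bar a\lambda)|$ be the hyperbolic distance in $\D$, with $\beta(\lambda,a)=\infty$ if $|\lambda|=1$. By \eqref{eq:rho},
\[
 \rho_{\tau_a}(z)\le C\Big(1-\Big|\frac{z_1-a}{1-\bar az_1}\Big|^2\Big)^2\le Ce^{-4\beta(z_1,a)}\qquad(z\in\cB).
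\]
If the points of $\Lambda\subset\D$ have mutual distances at least $1$, then comparison of areas shows that a hyperbolic disc of radius $t$ contains at most $Ce^{2t}$ of them. Hence, for every such $\Lambda$ and every $L\ge1$,
\begin{equation}\label{eq:tail}
 \sum_{a\in\Lambda,\ \beta(z_1,a)>L}\rho_{\tau_a}(z)\le Ce^{-2L}\qquad(z\in\cB).
\end{equation}

Let $Y$ be the union of the closures of the discs of $\cX$ other than $\Delta$, and let $Y'$ be the corresponding union for the discs of $\cG$. Both are compact and disjoint from $\partial\Delta=\cB\cap\{|z_1|=1\}$. Choose $L\ge1$ such that the right side of \eqref{eq:tail} is at most $\eta/2$ and $\beta(z_1,0)\le L$ on $Y$. Put
\[
 N_a=\{z\in\cB:\beta(z_1,a)\le L\},
\]
so that $\tau_a(Y)\subset N_a$. Let $\Sigma=\sum_{\gamma\in\cG}\rho_\gamma$. By (S2), $\Sigma\le\eps$ on $\partial\Delta$. The sets $N_a$ approach $\partial\Delta$ as $|a|\to1$, so there is $s<1$ such that
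\[
 N_a\cap Y'=\emptyset\quad\text{and}\quad\Sigma\le\eps+\eta/2\text{ on }N_a\qquad(|a|>s).
\]
Let $\Lambda$ be a maximal subset of $\{s<|a|<1\}$ with mutual hyperbolic distances at least $3L$. The sets $N_a$, $a\in\Lambda$, are pairwise disjoint.

We claim that $\cG'=\cG\cup\{\tau_a:a\in\Lambda_0\}$ is $(\eps+\eta)$-sparse for every finite $\Lambda_0\subset\Lambda$. By \eqref{eq:tail}, the sum $\Sigma'=\sum_{\gamma\in\cG'}\rho_\gamma$ satisfies
\begin{align*}
 \Sigma'&\le\Sigma+\eta/2&&\text{outside }\textstyle\bigcup_{a\in\Lambda_0}N_a,\\
 \Sigma'&\le\rho_{\tau_a}+\eps+\eta&&\text{on }N_a,\ a\in\Lambda_0.
\end{align*}
This gives (S1). The closed discs of $\cG'$ make up the sets $\overline\Delta$, $Y'$ and $\tau_a(Y)$, $a\in\Lambda_0$. On $\overline\Delta$, all the new terms $\rho_{\tau_a}$ vanish. On $Y'$, the first estimate applies. On $\tau_a(Y)$, the second applies and $\rho_{\tau_a}=0$. This gives (S2). Finally, the sets $\partial\Delta$, $Y'$ and $\tau_a(Y)$, $a\in\Lambda_0$, are pairwise disjoint. So (S3) follows from the same property of $\cG$ and of $\cX$.

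It remains to choose $\Lambda_0$. By maximality, each point of $\{s<|a|<1\}$ is within hyperbolic distance $3L$ of $\Lambda$. So every point of the unit circle is a non-tangential limit of points of $\Lambda$, and Fatou's theorem yields
\begin{equation}\label{eq:dom}
 \sup_{a\in\Lambda}|g(a,0)|=\sup_\Delta|g|\qquad(g\in\cH_m).
\end{equation}
Exhaust $\Lambda$ by an increasing sequence of finite sets $\Lambda_n$. Suppose that for each $n$ there is $g_n\in\cH_m$ with $\max_K|g_n|>\max_{a\in\Lambda_n}|g_n(a,0)|+\eta$. Then a locally uniform limit of a subsequence contradicts \eqref{eq:dom}. Since $\tau_a(0)=(a,0)$, some $\Lambda_n$ can serve as $\Lambda_0$.
\end{proof}

Repeating this construction leads to a copy of $X$ on which a given function almost attains its maximum at an interior point.

\begin{thm}\label{thm:rigid}
Let $P\subset X$ be finite, $m\ge1$ and $\eps>0$. Then there is an $\eps$-sparse set $\cG$ such that for every $g\in\cH_m$, some $\gamma\in\cG$ satisfies $\diam g(\gamma P)\le\eps$.
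\end{thm}

\begin{proof}
For each $E\in\cX$, choose a compact set $K_E\subset E$ whose interior relative to $E$ contains all points of $E$ that belong to $P\cup\{0\}$ or to another disc of $\cX$. Let $K=\bigcup_EK_E$. There is $\delta>0$ such that
\begin{equation}\label{eq:max}
 g\in\cH_m,\quad\max_K|g|\le|g(0)|+2\delta\quad\Longrightarrow\quad\diam g(P)\le\eps.
\end{equation}
Otherwise, Montel's theorem would produce $g\in\cH_m$ which is not constant on $P$ and satisfies $\max_K|g|=|g(0)|$. A holomorphic map from a disc to $\C^m$ whose Euclidean norm has a local maximum is constant. So $g$ would be constant on $\Delta$, then on each disc of $\cX$ meeting $\Delta$, and so on. As $X$ is connected, $g$ would be constant on $X$, a contradiction.

Fix an integer $n\ge1/\delta$, and let $\cG_0=\{\mathrm{id}\}$. Given a $(k\eps/n)$-sparse set $\cG_k$, apply Lemma \ref{lem:enlarge} successively to the finitely many sets $\gamma K_E$, where $\gamma\in\cG_k$ and $E\in\cX$. Choose the numbers $\eta$ to be at most $\delta$ and to have sum at most $\eps/n$. We obtain a $((k+1)\eps/n)$-sparse set $\cG_{k+1}\supset\cG_k$ such that
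\[
 \max_{\gamma K}|g|\le M_{k+1}(g)+\delta\qquad(\gamma\in\cG_k,\ g\in\cH_m),
\]
where $M_k(g)=\max_{\gamma\in\cG_k}|g(\gamma(0))|$. Let $\cG=\cG_n$.

If $g\in\cH_m$, then $0\le M_0(g)\le\dots\le M_n(g)\le1$. So $M_{k+1}(g)\le M_k(g)+\delta$ for some $k<n$. Choose $\gamma\in\cG_k$ with $|g(\gamma(0))|=M_k(g)$. Then $g\circ\gamma$ satisfies the hypothesis of \eqref{eq:max}.
\end{proof}

We now combine this with Proposition \ref{prop:connect} to deal with one value of $f$. Part (c) below keeps the discs for the other values available for later use.

\begin{prop}\label{prop:one}
Let $f,w,\cD_0,\cD_1,P$ and $\eps$ be as in Proposition \ref{prop:connect}, and let $m\ge1$. Then there are $F\in A(\B,\Omega)$ and a finite set $\cG\subset\Aut(\B)$ such that
\begin{enumerate}
\item $|F\circ\gamma-f|<\eps$ on $P$ for every $\gamma\in\cG$;
\item for every $g\in\cH_m$, some $\gamma\in\cG$ satisfies $\diam g(\gamma(P\cap\bigcup\cD_0))\le\eps$;
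\item the closed discs $\gamma\overline D$, for $(\gamma,D)\in\cG\times\cD_1$, are pairwise disjoint, and $F\circ\gamma=f$ on $D$ for each such pair.
\end{enumerate}
\end{prop}

\begin{proof}
We first apply Proposition \ref{prop:connect} with $\eps/2$ and replace $f$ by the resulting map. The assertion is invariant under automorphisms, so we may assume that the disc $E$ in part (c) of that proposition is $\Delta$. Thus we have a web $\cX\supset\cD_0$ containing $\Delta$, with union $X$, such that $f=w$ on $X$ and $|f-w|\le C|z_2|^4$. Moreover, $\overline X$ is disjoint from the closures of the discs of $\cD_1$.

For $D\in\cD_1$, let $h_D$ be the product of the $\ell_E^4$ over all $E\in\cX\cup\cD_1$ other than $D$, and put $e_D=h_D/(h_D\circ R_D)$. The function
\[
 \rho=|f-w|+\sum_{D\in\cD_1}|e_D|+\prod_{E\in\cX}|\ell_E|^4
\]
satisfies \eqref{eq:rho}. Its zero set is $\overline X$, and $\rho\ge1$ on $\overline D$ for $D\in\cD_1$. Let $0<\eta<\min(\eps,1/2)$ be smaller than the values of $\rho$ on $P\setminus X$. Let $\cG$ be the $\eta$-sparse set given by Theorem \ref{thm:rigid} for $P\cap X$. Then (b) holds.

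By (S1), at each point the sum of all the $\rho_\gamma$ except a largest one is at most $\eta$. Together with (S2), this gives
\begin{equation}\label{eq:others}
 \sum_{\gamma'\ne\gamma}\rho_{\gamma'}(\gamma z)\le\eta\qquad\text{if }\gamma\in\cG\text{ and either }\rho(z)>\eta\text{ or }z\in X.
\end{equation}
This applies to all $z\in P$ and all $z\in\overline D$, $D\in\cD_1$. In particular, the closed discs in (c) are pairwise disjoint. Put
\[
 F_0=w+\sum_{\gamma\in\cG}(f-w)\circ\gamma^{-1}.
\]
By (S1), every value of $F_0$ is within $\eta$ of $f(\cB)$. By \eqref{eq:others}, $|F_0\circ\gamma-f|\le\eta$ on $P$ and on each $D\in\cD_1$.

It remains to remove the error on the discs. Let $\mathcal Y$ be the Banach space of families $y=(y_{\gamma,D})$, indexed by $\cG\times\cD_1$, of continuous maps $\overline D\to\C^N$ that are holomorphic on $D$, with the supremum norm. Define $Q:A(\B)^N\to\mathcal Y$ and $T:\mathcal Y\to A(\B)^N$ by
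\[
 (Qv)_{\gamma,D}=v\circ\gamma|_{\overline D},\qquad
 Ty=\sum_{\gamma,D}\big(e_D\cdot(y_{\gamma,D}\circ R_D)\big)\circ\gamma^{-1}.
\]
Then $\|T\|\le\|\rho\|_\infty+1$ by (S1), and $\|QT-1\|\le\eta<1/2$ by \eqref{eq:others}. Let $y_{\gamma,D}=(f-F_0\circ\gamma)|_{\overline D}$ and
\[
 F=F_0+T(QT)^{-1}y.
\]
Then $F$ satisfies (c), and $|F-F_0|\le2\eta(\|\rho\|_\infty+1)$. Since $\rho$ does not depend on $\eta$, taking $\eta$ small ensures that $F\in A(\B,\Omega)$ and that $|F\circ\gamma-f|<\eps/2$ on $P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
We first prove (a) and (b), by induction on the number of values that $f$ takes on $\bigcup\cD$. If there are none, take $F=f$ and $\cG=\{\mathrm{id}\}$. Otherwise, let $w$ be one of them, let $\cD_0$ consist of all discs of $\cD$ on which $f=w$, and let $\cD_1=\cD\setminus\cD_0$. Proposition \ref{prop:one}, applied with $\eps/2$, gives $F_1$ and $\cG_1$. The family
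\[
 \cD'=\{\gamma D:\gamma\in\cG_1,\ D\in\cD_1\}
\]
is separated, $F_1$ is constant on each of its discs, and $F_1$ takes one value fewer on their union. Apply the inductive hypothesis to $F_1$, $\cD'$, $\bigcup_{\gamma\in\cG_1}\gamma P$ and $\eps/2$ to obtain $F$ and $\cG_2$. Let $\cG=\{\gamma_2\gamma_1:\gamma_1\in\cG_1,\gamma_2\in\cG_2\}$. Then (a) holds.

Given $g\in\cH_m$, first choose $\gamma_2\in\cG_2$ for $g$ according to the inductive hypothesis. Then choose $\gamma_1\in\cG_1$ for $g\circ\gamma_2$ according to Proposition \ref{prop:one}\,(b). Let $p,p'\in P\cap\bigcup\cD$ with $f(p)=f(p')$. If this value is $w$, then $|g(\gamma_2\gamma_1p)-g(\gamma_2\gamma_1p')|\le\eps$ by the choice of $\gamma_1$. If not, then $\gamma_1p$ and $\gamma_1p'$ lie in $\bigcup\cD'$ and have the same image under $F_1$, so the inequality holds by the choice of $\gamma_2$. This proves (b).

Finally, let $w_0\in\Omega$. Apply Proposition \ref{prop:connect} to $F$, with $w=w_0$, no discs, and the finite set $\bigcup_{\gamma\in\cG}\gamma P$. We obtain $\widetilde F\in A(\B,\Omega)$ which still satisfies (a) and takes the value $w_0$ at some point of $\B$. Write this point as $\alpha(0)$ with $\alpha\in\Aut(\B)$, and replace $F$ by $\widetilde F\circ\alpha$ and $\cG$ by $\alpha^{-1}\cG$.
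\end{proof}

In view of Lemma \ref{lem:examples} and Proposition \ref{prop:reduction}, this also completes the proof of Theorem \ref{thm:retract}.

\begin{rem*}
The hypothesis on $\Omega$ cannot be dropped. If $\Omega=\{1<|w|<2\}\subset\C$, then every holomorphic map $\B\to\Omega$ has a bounded holomorphic square root, whereas the coordinate function on $\Omega$ has none.
\end{rem*}

\section{Consequences}

\begin{proof}[Proof of Theorem \ref{thm:corona}]
The shell $\Omega=\{w\in\C^2:\delta<|w|^2<1\}$ is simply connected. Let $f=(f_1,f_2)$ and $\Theta$ be given by Theorem \ref{thm:retract}, so that $\Theta(f_i)=w_i$. If $f_1g_1+f_2g_2=1$ with $g_1,g_2\in H^\infty(Z)$, then
\[
 w_1\Theta(g_1)+w_2\Theta(g_2)=1\quad\text{on }\Omega.
\]
By Hartogs' theorem, the functions $\Theta(g_i)$ extend holomorphically to $\B_2$, and the identity persists. This is impossible at $w=0$.
\end{proof}

For the varieties of \cite{DRS1,Hartz}, we obtain a complete answer.

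\begin{cor}
Let $I$ be a proper radical homogeneous ideal. Then $Z^0(I)$ is dense in the maximal ideal space of $H^\infty(Z^0(I))$ if and only if $\dim V(I)\le1$.
\end{cor}

\begin{proof}
By Theorem \ref{thm:corona}, only the case of dimension one needs proof. Then $Z=Z^0(I)$ is a union of $r$ distinct discs $\D\zeta_j$ with $|\zeta_j|=1$. Let $f=(f_1,\ldots,f_n)$ be bounded, holomorphic and bounded below on $Z$, and let $J$ be the ideal generated by the $f_i$. The function $e=(1-\langle f,f(0)\rangle/|f(0)|^2)^r$ satisfies $1-e\in J$.

By Carleson's theorem, $\sum_if_ig_i=1$ has a bounded holomorphic solution on each disc. The products $eg_i$ vanish to order $r$ at the origin on each disc. Hence they are restrictions of functions $\sum_jp_j(z)v_{ij}(\langle z,\zeta_j\rangle)$ with $v_{ij}\in H^\infty(\D)$, where $p_j$ is a product of $r-1$ linear forms vanishing on all discs except the $j$th. So $eg_i\in H^\infty(Z)$. It follows that $e\in J$, and thus $1\in J$.
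\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:banach}]
Write $X\prec Y$ if $X$ is isomorphic to a complemented subspace of $Y$, and let $E=H^\infty(\B_2)$. There are points $a_k\in\D$ and functions $b_k\in H^\infty(\D)$ with $b_k(a_l)=\delta_{kl}$ and $\sup_\D\sum_k|b_k|<\infty$; see \cite[Theorem VII.2.1]{Garnett}. The map $(g_k)\mapsto\sum_kb_k(t)g_k(z)$ from $\ell^\infty(E)$ to $H^\infty(\D\times\B_2)$ is bounded, and restriction to the slices $t=a_k$ is a left inverse. Using Theorem \ref{thm:retract} twice, we obtain for every $d\ge2$
\[
 \ell^\infty(E)\prec H^\infty(\D\times\B_2)\prec H^\infty(\B_d)\prec E\prec\ell^\infty(E).
\]
The space $\ell^\infty(E)$ is isomorphic to its own countable $\ell^\infty$-sum. So Pe\l czy\'nski's decomposition method \cite[Section 2.a]{LT} shows that $H^\infty(\B_d)$ is isomorphic to $\ell^\infty(E)$.

Now let $\Omega$ be the open unit ball of the dual of the matrix algebra $M_n$. The linear functions form an isometric copy of $M_n$ in $H^\infty(\Omega)$, and taking the derivative at $0$ is a contractive projection onto it. By Theorem \ref{thm:retract}, $E$ contains a contractively complemented isometric copy of each $M_n$. Hence $(\bigoplus_nM_n)_{\ell^\infty}\prec\ell^\infty(E)$. Compression to the upper left corners embeds $\mathcal B(\ell^2)$ into this sum, and a weak-$*$ limit along a free ultrafilter is a left inverse. Finally, $\mathcal B(\ell^2)$ fails the approximation property \cite{Szankowski}, and this property passes to complemented subspaces.
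\end{proof}

\end{document}
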